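\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Col}{Col}
\DeclareMathOperator{\Sha}{Sha}
\DeclareMathOperator{\HH}{H}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\oo}{\mathfrak o}
\newcommand{\OO}{\mathcal O}
\newcommand{\mat}[4]{\left(\begin{smallmatrix}#1&#2\\#3&#4\end{smallmatrix}\right)}

\begin{document}

\title[The $\mu$-invariant of almost abelian fields]{On the $5$-adic $\mu$-Invariant of Almost Abelian Fields}
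\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Iwasawa's conjecture $\mu=0$ at the prime $5$ for all central extensions of $k(\sqrt5)/\Q$, where $k$ is any imaginary quadratic field in which $5$ splits. This covers all cyclotomic extensions of every quartic field that contains $\sqrt5$ and has exactly two real places. The same method gives an analogue of the theorem of Gillard and Schneps for Bianchi modular forms over five split prime $\Z_p$-extensions, with $p\le7$.
\end{abstract}
\maketitle

\section*{Introduction}

Iwasawa conjectured that the invariant $\mu_p(L)$ of the cyclotomic $\Z_p$-extension of a number field $L$ is always zero. For abelian fields this is the theorem of B.~Ferrero and L.~Washington \cite{FW}. It is the input that allows M.~Witte \cite{Wi} to pass from the main conjecture for single characters to its equivariant form. For odd $p$ the vanishing of $\mu$ ascends in Galois $p$-extensions \cite{Iw}. These two results settle the conjecture for a Galois extension $L/\Q$ if all irreducible representations of its group in characteristic $p$ are one-dimensional.

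In this article we prove the conjecture at $p=5$ for a class of fields with two-dimensional representations. There is no hypothesis on class numbers or on the ramification of $L/k(\sqrt5)$.

\begin{thm}[see Theorem~\ref{thm:main} and Corollary~\ref{cor:quartic}]\label{thm:intro}\
\begin{enumerate}
\item Let $k$ be an imaginary quadratic field in which $5$ splits. Let $L\supset k(\sqrt5)$ be a finite Galois extension of $\Q$ such that $\Gal(L/k(\sqrt5))$ is central in $\Gal(L/\Q)$. Then $\mu_5(L)=0$.
\item Let $K$ be a quartic field with exactly two real places and with $\sqrt5\in K$. Then $\mu_5(K(\zeta_m))=0$ for every $m\geq1$.
\end{enumerate}
\end{thm}

For instance, (ii) applies to $K=\Q(\sqrt[4]5)$. The fields in (i) are almost abelian in the sense of G.~Anderson \cite{An}. Non-abelian ones exist for every $k$, by Tate's theorem on lifting projective Galois representations.

Our second result concerns the $\Z_p$-extension of an imaginary quadratic field that ramifies at a single split prime. For Hecke characters, the analytic $\mu$-invariant of such an extension was determined by R.~Gillard \cite{Gi} and L.~Schneps \cite{Sc}.

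\begin{thm}[see Theorem~\ref{thm:bianchi}]\label{thm:intro2}
Let $(k,p)$ be one of
\begin{gather*}
(\Q(\sqrt{-7}),2),\quad(\Q(\sqrt{-2}),3),\quad(\Q(\sqrt{-11}),3),\\
(\Q(\sqrt{-1}),5),\quad(\Q(\sqrt{-3}),7),
\end{gather*}
and let $\pi$ be a prime of $k$ over $p$. Every $\pi$-ordinary, residually non-Eisenstein Bianchi eigenform of weight two and trivial character has vanishing analytic $\mu$-invariant over the $\Z_p$-extension of $k$ unramified outside $\pi$.
\end{thm}

The closest earlier work is that of W.~He and X.~Yan \cite{HY}, which continues a homological approach of H.-S.~Sun and M.~Kim. They reduce the vanishing of the analytic cyclotomic $\mu$-invariant of weight two newforms to a conjecture on the joint distribution of cusps, with one coordinate for each pair $\pm\eta$ of roots of unity in $\Z_p$. Using the congruence subgroup property, they prove the case of one coordinate, which suffices for $p=2,3$. For results in which the form is fixed and $p$ is large, see \cite{PT}.

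We do not prove the conjecture of He and Yan, and our results fall well short of Iwasawa's conjecture for two-dimensional representations at all primes. Our starting point is again a statement in one coordinate: the measure attached to an ordinary modular symbol is non-zero modulo $p$. Over $\Q$ this is in essence a consequence of \cite{HY}, Theorem~1.4. We give a short direct proof that also works over imaginary quadratic fields of class number one. It uses modular symbols for $\SL_2(\Z[1/p])$, as introduced by H.~Darmon \cite{Da}, and a generation theorem of L.~Vaserstein.

A non-zero measure on $\Z_p^\times$ has vanishing $\mu$-invariant on some Teichm\"uller branch, but one cannot tell on which. The point of this article is that there are natural situations with $p\geq5$ in which this does not matter. In Theorem~\ref{thm:intro2} the global units leave only one branch. In Theorem~\ref{thm:intro} we first pass to Galois cohomology by means of Kato's Euler system. There, the two branches of each parity become isomorphic.

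The article is organised as follows. Section~\ref{sec:symbols} collects the facts on modular symbols that we need, and Section~\ref{sec:nonvan} contains the non-vanishing theorem. In Section~\ref{sec:L} we apply it to $p$-adic $L$-functions and prove Theorem~\ref{thm:intro2}. Section~\ref{sec:coh} draws the consequences for Iwasawa cohomology. The main theorem is proved in the last section.

\section{Modular Symbols}\label{sec:symbols}

Let $\oo$ be either $\Z$ or the ring of integers of an imaginary quadratic field of class number one, and let $Q$ be its field of fractions. Fix a prime element $\pi$ with completion $\oo_\pi=\Z_p$ and an element $N\in\oo$ prime to $\pi$. Set $R=\oo[1/\pi]$.

We write $\Delta$ for the group of divisors of degree zero on $\PP^1(Q)$ and put $[x]=\{x\}-\{\infty\}$. The entries of a matrix are always called $\mat abcd$. The groups $\Gamma(M)\subset\Gamma_1(M)\subset\Gamma_0(M)$ are the usual congruence subgroups of $\SL_2(\oo)$. Let $\F$ be a field.

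\begin{defn}
A \emph{symbol} of level $M$ and character $\psi\colon(\oo/M)^\times\to\F^\times$ is a homomorphism $\varphi\colon\Delta\to\F$ with $\varphi(\gamma D)=\psi(d)\varphi(D)$ for all $\gamma\in\Gamma_0(M)$. It is a \emph{boundary symbol} if $\varphi([\gamma\infty])=0$ for all $\gamma\in\Gamma_1(M)$. A symbol of level $N\pi$ is \emph{ordinary} if there is an $\alpha\in\F^\times$ such that
\begin{equation}\label{eq:U}
\sum_{b\in\oo/\pi}\varphi\bigl(\mat1b0\pi D\bigr)=\alpha\varphi(D)\qquad\text{for all }D\in\Delta.
\end{equation}
\end{defn}

For a prime element $l\equiv1\bmod M$, taken positive if $\oo=\Z$, set
$$
(T_l\varphi)(D)=\varphi\bigl(\mat l001D\bigr)+\sum_{b\in\oo/l}\varphi\bigl(\mat1b0lD\bigr).
$$

\begin{lem}\label{lem:eis}
If $\varphi$ is a boundary symbol, then $T_l\varphi=(1+|\oo/l|)\varphi$.
\end{lem}
\begin{proof}
The function $x\mapsto\varphi([x])$ is invariant under $\Gamma_1(M)$. Represent $x$ by a primitive vector $v\in\oo^2$ and let $g$ be one of the matrices in $T_l$. One of $gv$ and $l^{-1}gv$ is primitive, and it is congruent modulo $M$ to $uv$ for an upper unipotent $u\in\SL_2(\oo)$. Primitive vectors that are congruent modulo $M$ are equivalent under $\Gamma(M)$. Hence $\varphi([gx])=\varphi([x])$ for all $x$, and so $\varphi(gD)=\varphi(D)$ for all $D$.
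\end{proof}

The ring $R$ is a ring of $S$-integers with infinitely many units, and $S$ contains a finite place. Therefore the following theorem applies to it.

\begin{thm}[Vaserstein \cite{Va}, with the corrections of Liehl \cite{Li}]\label{thm:vas}
The group
$$
\Gamma_R=\{\gamma\in\SL_2(R)\mid c\equiv0,\ a\equiv d\equiv1\bmod NR\}
$$
is generated by the matrices $\mat1x01$ and $\mat10{Nx}1$ with $x\in R$.
\end{thm}

As a first application we recall a form of Ihara's lemma.

\begin{lem}\label{lem:ihara}
Let $\varphi$ be a symbol of level $N$. Assume that there is a $\beta\in\F^\times$ with $\varphi(D)=\beta\varphi\bigl(\mat\pi001D\bigr)$ for all $D$. Then $\varphi$ is a boundary symbol.
\end{lem}
\begin{proof}
The symbol is invariant under the conjugates of $\Gamma_1(N)$ by all powers of $\mat\pi001$, and hence under $\Gamma_R$ by Theorem~\ref{thm:vas}. Thus $\gamma\mapsto\varphi(\{\gamma x\}-\{x\})$ is a homomorphism on $\Gamma_R$ that does not depend on $x$. It vanishes on the generators, since each of them fixes $0$ or $\infty$.
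\end{proof}

\section{The Non-Vanishing Theorem}\label{sec:nonvan}

In this section $\varphi$ is an ordinary symbol of level $N\pi$, with eigenvalue $\alpha$ and character $\psi=\psi_N\psi_\pi$. We first extend it to a symbol for $\Gamma_R$. Set
$$
G=\{g\in\GL_2(R)\mid \det g\in\pi^{\Z},\ c\in NR\},\qquad
\chi(g)=\alpha^{v_p(\det g)}\psi_N(d)^{-1}.
$$
Then $\chi$ is a character of $G$ that is trivial on $\Gamma_R$. Let $\lambda\colon\Q_p^\times\to\F^\times$ be the character that agrees with $\psi_\pi$ on $\Z_p^\times$ and satisfies $\lambda(\pi)=\alpha^2\psi_N(\pi)^{-1}$.

Let $V$ be the space of locally constant functions $h\colon\Q_p^2-\{0\}\to\F$ with $h(tv)=\lambda(t)h(v)$ for all $t\in\Q_p^\times$. The group $G$ acts by $(gh)(v)=h(g^{-1}v)$. Define $h_0\in V$ by
$$
h_0(x,y)=\begin{cases}\lambda(y)&\text{if }x\in y\Z_p,\\0&\text{otherwise.}\end{cases}
$$
A direct calculation gives
\begin{equation}\label{eq:rel}
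\begin{gathered}
\gamma h_0=\psi_\pi(a)h_0\quad(\gamma\in\Gamma_0(N\pi)),\qquad
\mat\pi00\pi h_0=\lambda(\pi)^{-1}h_0,\\
\sum_{b\in\oo/\pi}\mat\pi b01h_0=h_0.
\end{gathered}
\end{equation}
The following presentation of the principal series is well known; compare \cite{BL}.

\begin{lem}\label{lem:pres}
The elements $gh_0$ with $g\in G$ span $V$. All linear relations between them follow from the $G$-translates of \eqref{eq:rel}.
\end{lem}
\begin{proof}
The support of $gh_0$ is the cone over the ball $g\Z_p\subset\PP^1(\Q_p)$. Identify balls with oriented edges of the Bruhat-Tits tree. The group $G$ permutes them transitively, because it contains $\mat\pi001$ and a dense subgroup of $\SL_2(\Q_p)$. The stabiliser of $\Z_p$ is $\pi^{\Z}\Gamma_0(N\pi)$. So the first two relations leave one generator for each edge. The third expresses it through the $p$ edges that continue this edge.

By repeating this step, any finite combination of generators can be rewritten, for large $n$, in terms of the edges that point away from the standard vertex and end at distance $n$. Their balls are the fibres of $\PP^1(\Q_p)\to\PP^1(\Z/p^n)$. The corresponding functions have disjoint supports and are linearly independent. This proves the second claim. For the first, note that the quotient of any $h\in V$ by $gh_0$ is a locally constant function on $g\Z_p$, and subdivide until it is constant.
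\end{proof}

Let $V^*$ be the linear dual of $V$, with the contragredient action.

\begin{prop}\label{prop:ext}
There is a $\Gamma_R$-equivariant homomorphism $\Phi\colon\Delta\to V^*$ such that
$$
\Phi(D)(gh_0)=\chi(g)^{-1}\varphi(g^{-1}D)\qquad\text{for all }g\in G.
$$
\end{prop}
\begin{proof}
By Lemma~\ref{lem:pres} it suffices to check that the formula respects \eqref{eq:rel} for every $D$. For $\gamma\in\Gamma_0(N\pi)$ we have
$$
\chi(\gamma)^{-1}\varphi(\gamma^{-1}D)=\psi_N(d)\psi(a)\varphi(D)=\psi_\pi(a)\varphi(D).
$$
The second relation holds because $\chi\mat\pi00\pi=\lambda(\pi)$, and the third is \eqref{eq:U}. Equivariance follows since $\chi$ is trivial on $\Gamma_R$.
\end{proof}

\begin{thm}\label{thm:nonvan}
Let $\varphi$ be an ordinary symbol that is not a boundary symbol. Then $\varphi([a/\pi^n])\neq0$ for some $n\geq1$ and some $a\in\oo$ prime to $\pi$.
\end{thm}
\begin{proof}
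Assume that all these values vanish and set $m=\Phi([0])$. For $n\in\Z$, $b\in R$ and $g=\mat{\pi^n}b01$, the function $gh_0$ is supported over the disc $b+p^n\Z_p$, and
$$
m(gh_0)=\alpha^{-n}\varphi([-b/\pi^n]).
$$
This is zero whenever the disc does not contain $0$. The functions $gh_0$ for such discs span the space of all $h\in V$ that vanish at $e_1=(1,0)$ and $e_2=(0,1)$. Writing $\delta_v$ for evaluation at $v$, we obtain
$$
m=A\delta_{e_1}+B\delta_{e_2}\qquad\text{with }A,B\in\F.
$$

Consider the cocycle
$$
z\colon\Gamma_R\to V^*,\qquad z(\gamma)=\Phi([\gamma\infty])-A(1-\gamma)\delta_{e_1}.
$$
An upper unipotent matrix fixes $\infty$ and $e_1$, so $z$ vanishes on it. A lower unipotent matrix $u$ fixes $0$ and $e_2$. Hence $[u\infty]=(1-u)[0]$ and
$$
\Phi([u\infty])=(1-u)m=A(1-u)\delta_{e_1},
$$
so $z(u)=0$ as well. By Theorem~\ref{thm:vas}, $z$ is identically zero.

Now let $\gamma\in\Gamma_1(N\pi)$. The function $h_0$ vanishes at $e_1$ and at $\gamma e_1$. Therefore $\varphi([\gamma\infty])=z(\gamma)(h_0)=0$, and $\varphi$ is a boundary symbol.
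\end{proof}

\section{$L$-Elements}\label{sec:L}

From now on $\OO$ denotes the valuation ring of a sufficiently large finite extension of $\Q_p$, with uniformiser $\varpi$ and residue field $\F$. We fix embeddings of $\overline\Q$ into $\mathbb C$ and $\overline\Q_p$.

We begin with the Bianchi case. Let $(k,p)$ be as in Theorem~\ref{thm:intro2} and let $\oo$ be the ring of integers of $k$. In each of the five cases $k$ has class number one, $p$ splits, and $\oo^\times$ is the full torsion subgroup of $\oo_\pi^\times=\Z_p^\times$. The $\Z_p$-extension of $k$ unramified outside $\pi$ therefore has Galois group $\Z_p^\times/\oo^\times$.

Let $f$ be a cuspidal Bianchi eigenform of weight two, trivial character and level $N\pi$, whose $U_\pi$-eigenvalue $\alpha$ lies in $\OO^\times$. After division by a period, its modular symbol is a homomorphism $\varphi_f\colon\Delta\to\OO$ that is non-zero modulo $\varpi$. It is invariant under $\Gamma_0(N\pi)$ and under $\mat u001$ for $u\in\oo^\times$. The formula
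$$
\nu_f(a+p^n\Z_p)=\alpha^{-n}\varphi_f([a/\pi^n])
$$
defines an $\oo^\times$-invariant measure on $\Z_p^\times$, which interpolates the central values of the twists of $f$ of $\pi$-power conductor (cf.\ \cite{Tr}). Let $L_\pi(f)\in\OO[[\Z_p^\times/\oo^\times]]$ be its direct image, divided by $|\oo^\times|$. We call $f$ \emph{residually non-Eisenstein} if $a_l(f)\not\equiv1+|\oo/l|\bmod\varpi$ for some prime element $l\equiv1\bmod N\pi$.

\begin{thm}\label{thm:bianchi}
If $f$ is residually non-Eisenstein, then $L_\pi(f)$ is not divisible by $\varpi$.
\end{thm}
\begin{proof}
By Lemma~\ref{lem:eis} the reduction of $\varphi_f$ is not a boundary symbol. By Theorem~\ref{thm:nonvan}, $\nu_f$ is non-zero modulo $\varpi$. Since $\Z_p^\times=\oo^\times\times(1+2p\Z_p)$ and $\nu_f$ is $\oo^\times$-invariant, the same holds for its restriction to $1+2p\Z_p$. This restriction is $L_\pi(f)$.
\end{proof}

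For the rest of the article we take $\oo=\Z$ and $\pi=p$ odd. Let $\omega$ be the Teichm\"uller character, $\Lambda=\OO[[\Z_p^\times]]$, and $e_i\in\Lambda$ the idempotent of $\omega^i$.

\begin{defn}
A newform $f=\sum a_nq^n$ of weight $w$, level $N$ and character $\varepsilon$ is \emph{admissible} if $p\nmid N$, $2\leq w<p$, $a_p\in\OO^\times$, and the reduction $\bar\rho_f$ of its Galois representation $\rho_f$ is absolutely irreducible.
\end{defn}

Here $\rho_f$ is normalised so that the arithmetic Frobenius at $l\nmid Np$ has trace $a_l$. Let $f$ be admissible and let $\alpha$ be the unit root of $X^2-a_pX+\varepsilon(p)p^{w-1}$. For $D\in\Delta$ and $P\in\Z[z]$ of degree at most $w-2$, consider $2\pi i\int_Df(z)P(z)\,dz$. Take the $\pm$-parts of this pairing under $z\mapsto-z$ and divide them by periods $\Omega^\pm$, chosen so that the resulting values $I^\pm(D,P)$ lie in $\OO$ and generate the unit ideal. Put
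$$
\varphi^\pm(D)=I^\pm(D,1)-\varepsilon(p)p^{w-2}\alpha^{-1}I^\pm\bigl(\mat p001D,1\bigr).
$$
Then $\varphi^\pm$ satisfies \eqref{eq:U}, and
$$
\nu^\pm(a+p^n\Z_p)=\alpha^{-n}\varphi^\pm([a/p^n])
$$
defines an even, respectively odd, measure on $\Z_p^\times$. The $L$-element $L(f)=\nu^++\nu^-\in\Lambda$ is the $p$-adic $L$-function of \cite{MTT}.

\begin{prop}\label{prop:branch}
Let $f$ be admissible. Then $e_iL(f)\notin\varpi\Lambda$ for at least one even and at least one odd $i$.
\end{prop}
\begin{proof}
Fix a sign and omit it from the notation. We must show that $\nu$ is non-zero modulo $\varpi$. For $\gamma\in\Gamma_0(N)$ we have
\begin{equation}\label{eq:trans}
I(\gamma D,1)=\varepsilon(d)\,I(D,(cz+d)^{w-2}).
\end{equation}
So the reduction $\bar\varphi$ is an ordinary symbol of level $Np$ and character $\varepsilon\omega^{w-2}$. It satisfies $T_l\bar\varphi=a_l\bar\varphi$ for all primes $l\equiv1\bmod Np$.

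There is such an $l$ with $a_l\not\equiv2\bmod\varpi$. Otherwise, by the theorems of Chebotarev, Brauer-Nesbitt and Clifford, $\bar\rho_f$ would be trivial over $\Q(\zeta_{Np})$ and would have abelian image. By Lemma~\ref{lem:eis}, a boundary symbol with the Hecke eigenvalues of $f$ is therefore zero. In view of Theorem~\ref{thm:nonvan}, it remains to show that $\bar\varphi\neq0$.

Suppose $\bar\varphi=0$. If $w=2$, Lemma~\ref{lem:ihara} shows that the reduction of $I(\cdot,1)$ is a boundary symbol, hence zero. If $w>2$, then $\bar\varphi$ is itself the reduction of $I(\cdot,1)$. In this case $\Gamma_0(N)$ maps onto $\SL_2(\F_p)$ and $w-2<p$, so the polynomials $(cz+d)^{w-2}$ in \eqref{eq:trans} span all polynomials of degree at most $w-2$ modulo $p$. In both cases all values of $I$ are divisible by $\varpi$, contrary to the choice of the period.
\end{proof}

\section{Iwasawa Cohomology}\label{sec:coh}

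Let $\Q_\infty$ be the $\Z_p$-extension of $\Q$ and write $G_F$ for the absolute Galois group of a field $F$. For a finite $G_\Q$-module $M$ of $p$-power order set
$$
\Sha(M)=\Ker\Bigl(\HH^1(\Q_\infty,M)\to\prod_v\HH^1(\Q_{\infty,v},M)\Bigr),
$$
where $v$ runs through all places of $\Q_\infty$.

\begin{lem}\label{lem:mu}
Let $L/\Q$ be Galois of degree prime to $p$, and assume that $\F$ is a splitting field for $\Gal(L/\Q)$. Then $\mu_p(L)=0$ if and only if $\Sha(\rho)$ is finite for every irreducible representation $\rho$ of $\Gal(L/\Q)$ over $\F$.
\end{lem}
\begin{proof}
Let $X$ be the unramified Iwasawa module of $L_\infty=L\Q_\infty$, and let $X'$ be its quotient by the decomposition groups of the finitely many primes over $p$. The kernel of $X\to X'$ is finitely generated over $\Z_p$. Hence $\mu_p(L)=0$ if and only if $\Hom(X',\F)$ is finite. The primes not over $p$ split in every unramified $p$-extension of $L_\infty$. So $\Hom(X',\F)$ is the group of everywhere locally trivial classes in $\HH^1(L_\infty,\F)$. By Shapiro's lemma it equals $\Sha(\F[\Gal(L/\Q)])$, and this group ring is semisimple.
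\end{proof}

Let $f$ be admissible and let $T$ be a stable $\OO$-lattice in $\rho_f(1)$. It is unique up to homothety. We identify $\Z_p^\times$ with $\Gal(\Q(\zeta_{p^\infty})/\Q)$ and set
$$
\HH^1_{\mathrm{Iw}}(T)=\varprojlim_n\HH^1(\Z[\zeta_{p^n},1/p],T).
$$
We use Kato's explicit reciprocity law in the following form.

\begin{prop}[Kato]\label{prop:kato}
There are a $\Lambda$-linear map $\Col\colon\HH^1_{\mathrm{Iw}}(T)\to\Lambda$ and a family of Euler systems for $T$ with the following property. The images under $\Col$ of their classes in $\HH^1_{\mathrm{Iw}}(T)$ generate an ideal of finite index in $L'\Lambda$, where $L'$ is a twist of $L(f)$ by a power of the cyclotomic character.
\end{prop}
\begin{proof}
Unless stated otherwise, the references are to \cite{Ka}. The representation $\rho_f(1)$ is a Tate twist of Kato's $V(f^*)$, where $f^*$ is the dual form. Let $\gamma$ be an element of the lattice whose $\pm$-parts are bases of the $\pm$-parts of the lattice. By Theorems~12.5.(1) and 12.6 and Example~13.3, the integral zeta elements extend to Euler systems and generate a submodule of finite index in $\Lambda\mathbf z_\gamma$.

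Theorem~16.6 and Proposition~17.11 (see also \S17.13) provide a map $\Col$ with values in $\Lambda$ that sends $\mathbf z_\gamma$ to the $p$-adic $L$-function of Theorem~16.2. The periods in this function compare $\gamma^\pm$ with a differential that is good in the sense of \S17.5. This means that it generates the Dieudonn\'e lattice of the rank one quotient in the ordinary filtration.

It remains to compare these periods with $\Omega^\pm$. We may take the lattice to be the $f^*$-eigenlattice in parabolic cohomology. As $p\nmid N$ and $w<p$, the integral comparison theorem applies to it and shows that the newform generates the last step of the Hodge filtration of its Fontaine-Laffaille module (\cite{DFG}, \S1). Morphisms of such modules are strict, so this step maps isomorphically onto the module of the rank one quotient. Thus the newform is good, up to a Gauss sum of conductor prime to $p$, which is a unit.

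Finally, the Atkin-Lehner operator exchanges the eigenspaces of $f$ and $f^*$ and preserves the $p$-integral structures, since $p\nmid N$. Parabolic and compactly supported cohomology agree after localisation at $\bar\rho_f$, since $\bar\rho_f$ is irreducible. Hence Kato's periods agree with $\Omega^\pm$ up to units and the normalising power of $2\pi i$.
\end{proof}

For a representation $M$ over $\F$ we write $M^\vee$ for its linear dual.

\begin{thm}\label{thm:sha}
Let $f$ be admissible. Assume that $T/(\tau-1)T$ is free of rank one over $\OO$ for some $\tau\in G_{\Q(\zeta_{p^\infty})}$. Then $\Sha(\bar\rho_f^\vee\otimes\omega^j)$ is finite for at least one even and at least one odd $j$.
\end{thm}
\begin{proof}
Twisting shifts the indices of all branches by the same amount. By Propositions~\ref{prop:branch} and \ref{prop:kato} there are therefore an $i$ of any prescribed parity and an Euler system $z$ for $T$ such that $e_i\Col(z)\notin\varpi\Lambda$. We may view $e_iz$ as the class over $\Q_\infty$ of an Euler system for $T_i=T\otimes\omega^{-i}$ (\cite{Ru}, \S2.4 and \S9.6). This class is not torsion.

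Let $W=\Hom(T_i,\Q_p/\Z_p(1))$ and let $S$ be the Selmer group of $W$ over $\Q_\infty$ with the zero local condition at $p$. By \cite{Ru}, Theorems~2.3.2 and 2.3.3, the Pontryagin dual of $S$ is a torsion module, and its characteristic ideal divides the image of $e_iz$ under every linear form with values in $\OO[[\Gal(\Q_\infty/\Q)]]$.

The hypotheses of these theorems are the existence of $\tau$ and the irreducibility of $T_i/\varpi$ over $\Q_\infty$. The latter holds by Clifford's theorem, since $\Gal(\Q_\infty/\Q)$ is a pro-$p$ group, $p$ is odd, and $\bar\rho_f$ is absolutely irreducible. (That such hypotheses can replace Kato's large image condition was pointed out in \cite{Sk}, \S2.5.)

Taking the linear form $e_i\Col$, we see that $S[\varpi]$ is finite. Now $W[\varpi]\cong\bar\rho_f^\vee\otimes\omega^i$, and $\HH^0(\Q_\infty,W)=0$. Hence $\Sha(W[\varpi])$ injects into $S[\varpi]$.
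\end{proof}

\begin{rem}
Let $E/\Q$ be an elliptic curve with good ordinary reduction at $5$ and surjective representation on $E[5]$. Then the $5$-adic image contains $\SL_2(\Z_5)$, and Theorem~\ref{thm:sha} applies with a unipotent $\tau$. It shows that Conjecture~A of \cite{CS} holds at $5$ for $E$ or for its quadratic twist by $5$.
\end{rem}

\section{The Main Theorem}\label{sec:main}

We now take $p=5$. Then $\omega^2$ is the character of $\Q(\sqrt5)$, and there are only two powers of $\omega$ of each parity.

\begin{thm}\label{thm:main}
Let $k$ be an imaginary quadratic field in which $5$ splits. Let $L\supset k(\sqrt5)$ be a finite Galois extension of $\Q$ such that $Z=\Gal(L/k(\sqrt5))$ is central in $\Gal(L/\Q)$. Then $\mu_5(L)=0$.
\end{thm}
\begin{proof}
The Sylow $5$-subgroup of $\Gal(L/\Q)$ lies in $Z$ and is therefore normal. Since the vanishing of $\mu_5$ ascends in Galois $5$-extensions \cite{Iw}, we may replace $L$ by the fixed field of this subgroup. By Lemma~\ref{lem:mu} we then have to show that $\Sha(\rho)$ is finite for every absolutely irreducible representation $\rho$ of $\Gal(L/\Q)$ over $\F$.

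If $\rho$ is one-dimensional, this follows from the same lemma and the theorem of Ferrero-Washington. Assume that it is not. As $Z$ acts by scalars and has quotient $(\Z/2)^2$, the representation $\rho$ has dimension two and projective image $\Gal(k(\sqrt5)/\Q)$. An element outside $Z$ acts by a non-scalar matrix with scalar square, and so has trace zero. In particular $\rho$ is odd, and comparing characters gives
\begin{equation}\label{eq:selftwist}
\rho\otimes\omega^2\cong\rho.
\end{equation}
The next two lemmas verify the hypotheses of Theorem~\ref{thm:sha}.

\begin{lem}\label{lem:lift}
There are an admissible newform $f$ of weight $3$ and an integer $r$ such that $\bar\rho_f\cong\rho^\vee\otimes\omega^r$.
\end{lem}
\begin{proof}
The group $\Gal(L/k)$ is abelian. The restriction of $\rho^\vee$ to it is a sum of two characters whose quotient cuts out $k(\sqrt5)$, so it has the form $\theta\oplus\theta\omega^2$. Since $5$ splits in $k$, a decomposition group $G_{\Q_5}$ lies in $G_k$. By local class field theory, $\theta$ is a power of $\omega$ on inertia. For a suitable $r$, the representation $\rho^\vee\otimes\omega^r$ is thus reducible on $G_{\Q_5}$ and isomorphic to $1\oplus\omega^2$ on inertia. Its Serre weight is $3$.

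Being odd and dihedral, this representation is modular. By \cite{Ed}, Theorem~4.5, it arises from a newform $f$ of weight $3$ and level prime to $5$. If $a_5$ were not a unit, $\bar\rho_f$ would be irreducible on $G_{\Q_5}$ by Fontaine's theorem (\cite{Ed}, Theorem~2.6). Hence $f$ is admissible.
\end{proof}

\begin{lem}\label{lem:tau}
For this $f$ there is a $\tau\in G_{\Q(\zeta_{5^\infty})}$ such that $T/(\tau-1)T$ is free of rank one.
\end{lem}
\begin{proof}
Let $\delta$ be the quadratic character of $k$ and set $\eta=\delta\det\rho$. Then $\eta$ is even. On inertia at $5$ it equals $\theta^{-2}\omega^{-2}$, which is an even power of $\omega$.

We claim that $\delta$ does not lie in the group generated by $\eta$ and $\omega$. Suppose $\delta=\eta^s\omega^t$. Evaluation at complex conjugation shows that $t$ is odd. Then $\delta$ is an odd power of $\omega$ on inertia at $5$, although $k$ is unramified at $5$. This proves the claim.

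Hence there is a $\sigma\in G_\Q$ with $\eta(\sigma)=\omega(\sigma)=1$ and $\delta(\sigma)=-1$. The matrix $\rho(\sigma)$ has trace $0$ and determinant $-1$, so its eigenvalues are $1$ and $-1$. Let $\tau$ be the prime-to-$5$ component of $\sigma$ in the procyclic group that $\sigma$ generates. Then $\rho(\tau)=\rho(\sigma)$, and $\tau$ fixes $\Q(\zeta_{5^\infty})$. On $T$ it has finite order prime to $5$, and its eigenvalues are $1$ and $-1$. Thus $T$ is the sum of two eigenlattices of rank one.
\end{proof}

By Theorem~\ref{thm:sha}, the group $\Sha(\rho\otimes\omega^{j-r})$ is finite for an even and for an odd $j$. For one of the two, $j-r$ is even, and then $\rho\otimes\omega^{j-r}\cong\rho$ by \eqref{eq:selftwist}. Hence $\Sha(\rho)$ is finite, which proves Theorem~\ref{thm:main}.
\end{proof}

\begin{cor}\label{cor:quartic}
Let $K$ be a quartic field with exactly two real places and with $\sqrt5\in K$. Then $\mu_5(K(\zeta_m))=0$ for all $m\geq1$.
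\end{cor}
\begin{proof}
Write $K=\Q(\sqrt5,\sqrt\beta)$, where $\beta\in\Q(\sqrt5)$ has negative norm $\mathrm N\beta$. The Galois closure $\widetilde K$ is dihedral of degree $8$, and the centre of its group has fixed field $\Q(\sqrt5,\sqrt{\mathrm N\beta})$.

Write $\beta=(\sqrt5)^j\beta_0$ with $\beta_0$ a unit at $\sqrt5$. Then $\mathrm N\beta_0\equiv\beta_0^2\bmod\sqrt5$, so $\mathrm N\beta_0$ is a square in $\Q_5$. As $-1$ is also a square in $\Q_5$, so is the negative rational number
$$
x=5^{-j}\,\mathrm N\beta=(-1)^j\,\mathrm N\beta_0.
$$
Theorem~\ref{thm:main} therefore applies to $k=\Q(\sqrt x)$ and $L=\widetilde K(\zeta_m)$. The vanishing of $\mu$ passes to subfields.
\end{proof}

\begin{cor}
Let $L$ be as in Theorem~\ref{thm:main}, let $L'$ be a finite Galois $5$-extension of $L(\zeta_5)$, and let $\Sigma$ be a finite set of places containing those over $5$ and $\infty$. Then $\mu_5(L')=0$, and the maximal pro-$5$ extension of $L'\Q_\infty$ unramified outside $\Sigma$ has a free pro-$5$ Galois group.
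\end{cor}
\begin{proof}
The field $L(\zeta_5)$ again satisfies the hypothesis of the theorem, so $\mu_5(L')=0$ by \cite{Iw}. For fields containing $\zeta_5$ this is equivalent to the asserted freeness (\cite{NSW}, \S11.3).
\end{proof}

\begin{rem}
The last step of the proof of Theorem~\ref{thm:main} has no analogue for $p\geq7$. Indeed, for a two-dimensional $\rho$, taking determinants in \eqref{eq:selftwist} gives $\omega^4=1$.
\end{rem}

\end{document}
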